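\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{theoremA}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\CM}{\mathcal{M}}

\begin{document}
\title{Invariant measures and Leray's flux problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stationary Navier--Stokes system in a plane exterior domain has a solution with finite Dirichlet integral for every smooth boundary velocity, whatever its total flux. We also solve the flux problem in arbitrary smooth bounded three-dimensional domains under Navier's boundary condition, when the friction is at least twice the curvature. Both results come from integrating against an invariant measure of the Laplacian drifted by the unknown velocity. The method also gives an explicit a priori bound in the planar theorem of Korobkov, Pileckas and Russo. The three-dimensional Dirichlet problem remains open, but we reduce its a priori estimate to a thin boundary layer.
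\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\rr^m$, $m\in\{2,3\}$, be a domain with smooth, compact, non-empty boundary $\Gamma$ and outward unit normal $n$. With the viscosity scaled to one, a steady incompressible flow obeys
\begin{equation}\label{NS}
-\Delta u+(u\cdot\nabla)u+\nabla p=F,\qquad \div u=0\qquad\text{in }\Omega,
\end{equation}
and the classical boundary condition is
\begin{equation}\label{Dir}
u=a\qquad\text{on }\Gamma.
\end{equation}
In 1933 J. Leray, \cite{Le}, solved this problem when $a$ has zero flux through each component of $\Gamma$. The \emph{flux problem} asks whether this assumption can be removed; see \cite{Ga}.

In a bounded domain the total flux must vanish. Under this condition alone, the extension method of Leray and E. Hopf, \cite{Ho}, fails, \cite{Ta}. C. Amick, \cite{Am1}, treated plane flows with a reflection symmetry. M. Korobkov, K. Pileckas and R. Russo, \cite{KPR1}, solved the problem for all plane and all axially symmetric flows, and Z. Zhang, \cite{Zh}, has recently treated rough data and Lipschitz domains in these two classes. Their proofs are by contradiction and give no explicit bound on the solution.

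In a plane exterior domain fluid may escape to infinity, so there is no compatibility condition. Following Leray, one looks for a \emph{$D$-solution}, that is, one with $\nabla u\in L^2(\Omega)$. Existence is known for small fluxes, \cite{Ru}, under symmetry assumptions, \cite{KPR2}, and when the total flux is zero, \cite{KPR3}. To our knowledge the general case has remained open; see \cite{KR} for a survey of the plane exterior theory.

Our starting point is the work of L. Pessoa, S. Pigola and A. Setti, \cite{PPS}, on the operator $\Delta_X=\Delta-\langle X,\nabla\cdot\rangle$ for a non-gradient field $X$. They replace the volume by an invariant measure $e^{-f}d\mathrm{vol}$. The weighted defect $e^{-f}(X-\nabla f)$ is then divergence free, so it drops out of integrals over level sets, and this yields Green formulas and volume estimates.

This idea applies to \eqref{NS}. If $F=0$, the head pressure $\theta=p+|u|^2/2$ and the vorticity $\omega=\curl u$ satisfy $\Delta_u\theta=|\omega|^2$. When fluid crosses the boundary, Lebesgue measure is not invariant for $\Delta_u$ with Neumann condition, and the energy identity contains the uncontrolled term $\int_\Gamma\theta\,u\cdot n$. We integrate against the invariant measure instead, and this term disappears. Although the measure depends on the unknown flow, its density is controlled by $u\cdot n$ alone.

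\subsection{Main results for the Dirichlet condition}
All data are smooth up to the boundary. For \eqref{Dir} we set
\[
N=1+\|a\|_{C^2(\Gamma)}+\|F\|_{L^2(\Omega)}.
\]
Our first result settles the plane exterior flux problem.

\begin{theoremA}\label{th:ext}
Let $\Omega\subset\rr^2$ be an exterior domain, and let the disc $B_L$ contain $\rr^2\setminus\Omega$ and the support of $F$. For every $a$, problem \eqref{NS}, \eqref{Dir} has a smooth solution with
\[
\|\nabla u\|_{L^2(\Omega)}\le\exp\exp(CN),\qquad C=C(\Omega,L).
\]
\end{theoremA}

\begin{remark}
By \cite{KPR4}, every such $D$-solution converges uniformly to a constant vector at infinity. As in \cite{Le,KPR3}, we do not claim that this vector can be prescribed. That is a separate problem, which arises already for $a=0$.
\end{remark}

In bounded domains we obtain the following estimates.

\begin{theoremA}\label{th:bdd}
Let $\Omega$ be bounded and $\int_\Gamma a\cdot n=0$. There is $C=C(\Omega)$ such that:
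\begin{itemize}
\item[(a)] if $m=2$, problem \eqref{NS}, \eqref{Dir} is solvable, and every smooth solution satisfies $\|u\|_{H^1}\le\exp\exp(CN)$;
\item[(b)] if $m=3$, every smooth solution with $J=\|u\|_{H^1}>0$ satisfies
\[
J\le e^{CN}\bigl(1+\|\omega\|_{L^2(\{x\in\Omega\,:\,\operatorname{dist}(x,\Gamma)<1/J\})}\bigr).
\]
\end{itemize}
\end{theoremA}

Existence in (a) is the theorem of \cite{KPR1}; the bound and the direct proof are new. Part (b) does not solve the three-dimensional Dirichlet problem. It shows that the a priori bound can fail only if a fixed fraction of the enstrophy concentrates in a layer like the one in T. Kato's criterion for the inviscid limit, \cite{Ka}.

\subsection{Main result for the Navier condition}
If the wall exerts a finite friction $\beta$, however large, no symmetry is needed in dimension three. Let $e(u)$ be the symmetric gradient and let $T$ denote tangential parts. Given a function $\alpha$ and a tangent field $b$, consider
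\begin{equation}\label{Nav}
u\cdot n=\alpha,\qquad 2[e(u)n]_T+\beta u_T=b\qquad\text{on }\Gamma.
\end{equation}
Let $S=\nabla_\Gamma n$ be the shape operator and $\kappa$ its largest eigenvalue, so that $\kappa=1$ for the unit ball.

\begin{theoremA}\label{th:nav}
Let $\Omega\subset\rr^m$, $m\in\{2,3\}$, be bounded, and let $\beta\ge\max\{0,2\kappa\}$ on $\Gamma$. For all $F$, $b$ and $\alpha$ with $\int_\Gamma\alpha=0$, problem \eqref{NS}, \eqref{Nav} has a smooth solution. Every smooth solution satisfies
\[
\|u\|_{H^1}\le Ce^{C\|\alpha\|_\infty}\bigl(\|\alpha\|_{H^{3/2}(\Gamma)}+\|b\|_{H^{1/2}(\Gamma)}+\|F\|_{L^2}\bigr),\qquad C=C(\Omega,\beta).
\]
\end{theoremA}

For $m=2$, existence under a friction condition of this kind is due to G. Galdi and T. Yamamoto, \cite{GY}, by the method of \cite{KPR1}. We know of no earlier result for arbitrary fluxes in general three-dimensional domains. In the plane, the a priori bound fails if the factor $2$ is lowered; see Example~\ref{ex:sharp}.

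\begin{remark}
Several tools have precedents. J. Frehse and M. R\r{u}\v{z}i\v{c}ka, \cite{FR}, estimated $\theta$ by duality with solutions of the adjoint drift equation. B. Pineau and V. Vicol, \cite{PV}, used a positive adjoint solution as an enstrophy weight for self-similar solutions. Supremum bounds independent of a solenoidal drift appear in \cite{BKNR}, and a logarithmic modulus of continuity in the plane in \cite{SSSZ}. Lemma~\ref{lem:head} is a dual form of Amick's observation, \cite{Am2}, that $\theta$ is monotone along the nodal lines of $\omega$.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{sec:inv} constructs the invariant measure and proves the weighted energy identity. Theorems~\ref{th:nav}, \ref{th:bdd} and \ref{th:ext} are proved in Sections~\ref{sec:nav}, \ref{sec:dir} and \ref{sec:ext}, respectively. The appendices contain the degree argument and an extension lemma.

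\section{Invariant measures of incompressible drifts}\label{sec:inv}

In this section $G\subset\rr^m$ is a smooth bounded domain and $u\in C^\infty(\overline G)$ is divergence free. Plane fields are regarded as spatial fields independent of $x_3$.

\subsection{Existence}
A measure $\rho\,dx$ is invariant for $\Delta_u$ with Neumann condition if $\int_G\rho\,\Delta_u\vp=0$ whenever $\partial_n\vp=0$. Equivalently, the field $Y=\nabla\rho+\rho u$ satisfies
\begin{equation}\label{inv}
\div Y=0\ \text{ in }G,\qquad Y\cdot n=0\ \text{ on }\partial G.
\end{equation}

\begin{lemma}
Problem \eqref{inv} has a solution $\rho\in C^\infty(\overline G)$ with $\rho>0$ on $\overline G$.
\end{lemma}

\begin{proof}
The form $B(\rho,\vp)=\int_G(\nabla\rho+\rho u)\cdot\nabla\vp$ defines a Fredholm operator $H^1\to(H^1)^*$ of index zero. It is not onto, because $B(\cdot,1)=0$. Hence its kernel contains some $\rho$ with $\rho_+\not\equiv0$. For smooth $\vp\ge0$, test with $\vp\min\{\rho_+/\eps,1\}$ to get
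\[
\int_G\min\{\rho_+/\eps,1\}\,(\nabla\rho+\rho u)\cdot\nabla\vp\le\int_{\{0<\rho<\eps\}}\vp|u||\nabla\rho|.
\]
Letting $\eps\to0$ gives $B(\rho_+,\vp)\le0$. Adding a constant to $\vp$ changes nothing, so this holds for every smooth $\vp$, and $B(\rho_+,\cdot)=0$. We may therefore assume $\rho\ge0$.

By elliptic regularity $\rho$ is a smooth solution of $\Delta\rho+u\cdot\nabla\rho=0$ with $\partial_n\rho=-\rho\,u\cdot n$. The strong maximum principle and Hopf's lemma give $\rho>0$.
\end{proof}

We write $\rho=e^{-f}$, so that $Y=e^{-f}(u-\nabla f)$ is the weighted defect of \cite{PPS}.

\subsection{Bounds independent of the drift}

\begin{lemma}\label{lem:level}
Let $H:\rr\to\rr$ be continuous and piecewise linear. Let either $V=\overline G$, or let $V$ be relatively open in $\overline G$, with $H=0$ on an interval containing the values of $f$ on the relative boundary of $V$. Then
\[
\int_V\nabla f\cdot\nabla H(f)=\int_{V\cap\partial G}H(f)\,u\cdot n.
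\]
\end{lemma}

\begin{proof}
Let $\Theta'(t)=e^tH'(t)$, with $\Theta=0$ on that interval in the second case. The functions $1_V\Theta(f)$ and $1_VH(f)$ are Lipschitz. By \eqref{inv},
\[
0=\int_VY\cdot\nabla\Theta(f)=\int_V(u-\nabla f)\cdot\nabla H(f).
\]
Now integrate the term containing $u$ by parts.
\end{proof}

We combine this with a form of Stampacchia's truncation lemma.

\begin{lemma}\label{lem:stamp}
Let $g\ge0$ be Lipschitz on a smooth bounded domain $G'$, with $|\{g>0\}|\le|G'|/2$. If $\int_{G'}|\nabla(g-t)_+|^2\le M\int_{\partial G'}(g-t)_+$ for all $t\ge0$, then
\[
\sup g\le C(G')\,M\,|\{g>0\}|^{1/m}.
\]
\end{lemma}

\begin{proof}
Put $v=(g-t)_+$, $\mu(t)=|\{g>t\}|$ and $y(t)=\int v$. Since $v$ vanishes on half of $G'$, the trace and Sobolev--Poincar\'e inequalities give
$\|v\|_{L^1(\partial G')}+\|v\|_{m/(m-1)}\le C\|\nabla v\|_1$. Thus
\[
\|\nabla v\|_1^2\le\mu\|\nabla v\|_2^2\le CM\mu\|\nabla v\|_1,
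\]
and H\"older's inequality yields $y\le CM\mu^{1+1/m}$. As $y'=-\mu$, the function $y^{1/(m+1)}$ decreases at rate at least $cM^{-m/(m+1)}$ while it is positive. It therefore vanishes for $t\ge CM\mu(0)^{1/m}$.
\end{proof}

\begin{proposition}\label{prop:osc}
$\osc_Gf+\|\nabla f\|_{L^2(G)}\le C(G)\|u\cdot n\|_{L^\infty(\partial G)}$.
\end{proposition}

\begin{proof}
Let $s$ be a median of $f$. By Lemma~\ref{lem:level}, both $(f-s)_+$ and $(s-f)_+$ satisfy the hypotheses of Lemma~\ref{lem:stamp} with $M=\|u\cdot n\|_\infty$. This bounds the oscillation. For the gradient, take $H(t)=t-s$.
\end{proof}

\subsection{A weighted energy identity}
Suppose now that $u$ solves \eqref{NS} in $G$, that is,
\begin{equation}\label{Lamb}
\curl\omega+\omega\times u+\nabla\theta=F.
\end{equation}
Multiplying by $Z\in H^1(G)$ and integrating by parts gives
\begin{equation}\label{test}
\int_G\omega\cdot(\curl Z+u\times Z)+\int_G\nabla\theta\cdot Z=\int_GF\cdot Z+\int_{\partial G}(\omega\times n)\cdot Z.
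\end{equation}
Since $\curl Y=\nabla\rho\times u+\rho\omega$ and $u\times Y=u\times\nabla\rho$, we have the cancellation
\begin{equation}\label{key}
\curl Y+u\times Y=\rho\,\omega.
\end{equation}
Taking $Z=Y$ and using \eqref{inv}, we obtain
\begin{equation}\label{energy}
\int_G\rho|\omega|^2=\int_GF\cdot Y+\int_{\partial G}(\omega\times n)\cdot Y.
\end{equation}

\section{The Navier condition}\label{sec:nav}

For a tangent vector $\tau$ we have
\[
(\omega\times n)\cdot\tau=2e(u)n\cdot\tau-2\,\partial_\tau u\cdot n,\qquad
\partial_\tau u\cdot n=\partial_\tau(u\cdot n)-Su_T\cdot\tau.
\]
Hence, when $u\cdot n=\alpha$, the second condition in \eqref{Nav} is equivalent to
\begin{equation}\label{Nav2}
\omega\times n=c-Ku_T,\qquad K=\beta-2S,\quad c=b-2\nabla_\Gamma\alpha.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:nav}]
By assumption $K\ge0$, so the form
\[
Q(v)=\int_\Omega|\curl v|^2+\int_\Gamma Kv_T\cdot v_T
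\]
is nonnegative. If $v$ is solenoidal and tangent to $\Gamma$, then
\begin{equation}\label{Reilly}
\int_\Omega\partial_iv_j\,\partial_jv_i=\int_\Gamma(v\cdot\nabla)v\cdot n=-\int_\Gamma Sv\cdot v.
\end{equation}
Since $\beta-S\ge\beta/2\ge0$, Poincar\'e's inequality for tangent fields gives, for such $v$,
\begin{equation}\label{coercive}
Q(v)=\int_\Omega|\nabla v|^2+\int_\Gamma(\beta-S)v\cdot v\ge C^{-1}\|v\|_{H^1}^2.
\end{equation}

Let $u$ be a smooth solution, let $N_0$ be the sum of the three norms in the statement, and put $M=\|\alpha\|_\infty\le CN_0$. Normalize $\min\rho=1$. By Proposition~\ref{prop:osc},
\[
1\le\rho\le e^{CM},\qquad\|\nabla\rho\|_2\le CN_0e^{CM}.
\]
On $\Gamma$ we have $Y=\nabla_\Gamma\rho+\rho u_T$. Thus \eqref{energy}, \eqref{Nav2} and $\rho\ge1$ imply
\[
Q(u)\le\int_\Omega F\cdot Y+\int_\Gamma\rho\,c\cdot u_T+\int_\Gamma(c-Ku_T)\cdot\nabla_\Gamma\rho.
\]
We estimate the last term by duality, using $\|\nabla_\Gamma\rho\|_{H^{-1/2}(\Gamma)}\le C\|\nabla\rho\|_2$. The result is
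\[
Q(u)\le Ce^{CM}N_0\bigl(N_0+\|u\|_{H^1}\bigr).
\]
Let $h$ be harmonic with $\partial_nh=\alpha$, so that $\|\nabla h\|_{H^1}\le CN_0$. Apply \eqref{coercive} to $v=u-\nabla h$ and use $Q(v)\le2Q(u)+2Q(\nabla h)$. Young's inequality then gives the stated estimate. Existence follows from Lemma~\ref{lem:degree}.
\end{proof}

\begin{example}[The factor $2$ is optimal]\label{ex:sharp}
Let $\Omega=\{1/2<r<1\}\subset\rr^2$ and let $\beta\in(0,2)$ be constant. For $k\ge0$ and $\lambda\in\rr$, the Hamel flows
\[
u=-\frac kr\,e_r+\lambda\frac{\gamma(r)}r\,e_\phi,\qquad\gamma(r)=1-(2-\beta)\int_r^1s^{1-k}\,ds,
\]
solve \eqref{NS} with $F=0$. Condition \eqref{Nav2} with $c=0$ holds on $r=1$. On $r=1/2$ it holds if $\gamma'(1/2)-(\beta+4)\gamma(1/2)=0$. This quantity is negative for $k=0$ and tends to $+\infty$ with $k$, so it vanishes for some $k$. Varying $\lambda$ then gives an unbounded family of solutions with the same data.
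\end{example}

\section{The Dirichlet condition}\label{sec:dir}

We treat two situations together. In both, $u$ is a smooth solution of \eqref{NS} in $G$ with $u=a$ on $\Gamma$.
\begin{itemize}
\item[(B)] $\Omega$ is bounded, $m\in\{2,3\}$, and $G=D=\Omega$.
\item[(E)] $\Omega$ and $L$ are as in Theorem~\ref{th:ext}, $G=\Omega\cap B_R$ with $R>L+4$, and $D=\Omega\cap B_{L+3}$. On $\Sigma=\partial B_R$ we impose
\begin{equation}\label{outer}
\omega=0,\qquad u\cdot n=\frac{\Phi}{2\pi R},\qquad\text{where }\ \Phi=-\int_\Gamma a\cdot n.
\end{equation}
\end{itemize}
In either case $\int_{\partial G}|u\cdot n|\le CN$. From now on $C$ depends only on $\Omega$ and $L$, never on $R$, and $\Lambda$ stands for any quantity $e^{CN}$. Both may change from line to line. We put $J=\|u\|_{H^1(D)}$ and $d=\operatorname{dist}(\cdot,\Gamma)$.

Fix $\delta_0\in(0,1/3)$, depending only on $\Omega$ and $L$, so small that $d$ is smooth on the closure of the collar $U=\{x\in\Omega:d<2\delta_0\}$. For $0<\delta\le\delta_0$ set
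\[
\eps(\delta)=\delta+\sup\{|f(x)-f(y)|:x,y\in\overline D,\ |x-y|\le\delta\}.
\]

\subsection{Continuity of the density}

\begin{lemma}\label{lem:mod}
We have $\osc_Df+\|\nabla f\|_{L^2(D)}\le CN$. If $m=2$ and $\delta_0$ is small enough, then also $\eps(\delta)\le CN/\log(1/\delta)$.
\end{lemma}

\begin{proof}
For $m=3$ this is Proposition~\ref{prop:osc}. Let $m=2$, and let $G'=\Omega$ in case (B) and $G'=\Omega\cap B_{L+4}$ in case (E). Since $\Gamma$ is smooth, we can take $\delta_0$ so small that $\pi\delta_0\le|G'|/2$ and that $c_t=\partial B_t(x)\cap\overline\Omega$ is an arc or a circle whenever $x\in\overline D$ and $t\le\sqrt{\delta_0}$.

Put $V=B_t(x)\cap\overline\Omega$. By Lemma~\ref{lem:level}, the functions $1_V(f-\max_{c_t}f)_+$ and $1_V(\min_{c_t}f-f)_+$ satisfy the hypotheses of Lemma~\ref{lem:stamp} in $G'$ with $M=N$. Hence
\begin{equation}\label{almostmax}
\min_{c_t}f-C_1Nt\le f\le\max_{c_t}f+C_1Nt\qquad\text{in }V.
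\end{equation}
Let $y\in\overline D$ with $|x-y|\le\delta$, and set $s_1=f(x)+C_1N\sqrt\delta$ and $s_2=f(y)-C_1N\sqrt\delta$. Suppose $s_2>s_1$. By \eqref{almostmax}, $f$ takes both values $s_1$ and $s_2$ on $c_t$ for each $t\in(\delta,\sqrt\delta)$. Let $H(s)=\min\{(s-s_1)_+,s_2-s_1\}$. The Cauchy--Schwarz inequality on each $c_t$, followed by Lemma~\ref{lem:level}, gives
\[
\frac{(s_2-s_1)^2}{4\pi}\log\frac1\delta\le\int_G|\nabla H(f)|^2=\int_{\partial G}H(f)\,u\cdot n\le CN(s_2-s_1).
\]
So in all cases $f(y)-f(x)\le CN/\log(1/\delta)$, which bounds $\eps(\delta)$.

A chain of discs now gives $\osc_Df\le CN$. The same truncation with $s_1=\min_{\overline D}f$ and $s_2=\max_{\overline D}f$ gives $\int_D|\nabla f|^2\le CN^2$.
\end{proof}

We normalize $\min_{\overline D}\rho=1$. Then
\begin{equation}\label{rho}
1\le\rho\le\Lambda\ \text{ in }D,\qquad\|\rho\|_{H^1(D)}\le\Lambda,\qquad\eps(\delta)\le\Lambda.
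\end{equation}

\subsection{Second derivatives of the density}
Fix a smooth $\zeta:\overline D\to[0,1]$ equal to $1$ on $U$ and to $0$ near $\partial D\setminus\Gamma$. Put $\sigma=\zeta\rho$ and $P=\|\sigma\|_{H^2(D)}$.

\begin{lemma}\label{lem:H2}
For every $\delta\le\delta_0$ we have $P\le\Lambda\bigl(\eps(\delta)J+\delta^{-1}J^{1/2}+1\bigr)$.
\end{lemma}

\begin{proof}
All norms are taken over $D$. We have $\partial_n\sigma=-\rho\,a\cdot n$ on $\Gamma$ and $\partial_n\sigma=0$ on the rest of $\partial D$. The $H^2$ estimate for the Neumann problem and \eqref{rho} give $P\le C\|\zeta\Delta\rho\|_2+\Lambda$.

The tensor $\mathcal T=\nabla\rho\otimes\nabla\rho-\frac12|\nabla\rho|^2I$ has divergence $\Delta\rho\,\nabla\rho$. Since $\Delta\rho=-u\cdot\nabla\rho$,
\begin{align*}
\int_D\zeta^2|\Delta\rho|^2&=\int_D\mathcal T:\nabla(\zeta^2u)-\int_\Gamma\mathcal Tn\cdot a\\
&\le C\|\nabla u\|_2\|\zeta\nabla\rho\|_4^2+C\|u\|_4\|\nabla\rho\|_2\|\zeta\nabla\rho\|_4+CN\int_\Gamma|\nabla\sigma|^2.
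\end{align*}
Here $\|u\|_4\le CJ$ and $\|\zeta\nabla\rho\|_4\le\|\nabla\sigma\|_4+\Lambda$, while $\int_\Gamma|\nabla\sigma|^2\le C\|\sigma\|_{H^1}P\le\Lambda P$. Therefore
\begin{equation}\label{P2}
P^2\le CJ\|\nabla\sigma\|_4^2+\Lambda(J+P+1).
\end{equation}

A partition of unity at scale $\delta$ provides a smooth function $\sigma_\delta$ with $\|\sigma-\sigma_\delta\|_\infty\le\Lambda\eps(\delta)$ and $\|\nabla^j\sigma_\delta\|_\infty\le\Lambda\delta^{-j}$ for $j\le2$. We apply the Gagliardo--Nirenberg inequality $\|\nabla w\|_4^2\le C\|w\|_\infty\|w\|_{H^2}$ to $w=\sigma-\sigma_\delta$ and obtain
\[
\|\nabla\sigma\|_4^2\le\Lambda\bigl(\eps(\delta)P+\delta^{-2}\bigr).
\]
Insert this into \eqref{P2} and use Young's inequality.
\end{proof}

\subsection{The enstrophy estimate}

\begin{proposition}\label{prop:ens}
For $\delta\le\delta_0$ let $J_\delta=\|\omega\|_{L^2(\{d<\delta\})}$. Then
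\[
\int_D|\omega|^2\le\Lambda(J_\delta+1)\bigl(P+\delta^{-1}+\eps(\delta)J\bigr)+\Lambda J.
\]
\end{proposition}

\begin{proof}
Let $A$ be a smooth extension of $a$ to $U$ with $\|A\|_{C^1}\le CN$. The field $w=\nabla\rho+\rho A$ equals $Y$ on $\Gamma$, so it is tangent there. Lemma~\ref{lem:ext} gives a solenoidal field $\Psi$, supported in $\{d\le\delta\}$, with $\Psi=Y$ on $\Gamma$ and
\[
d\,|\Psi|\le\Lambda\eps(\delta),\qquad\|\Psi\|_{H^1}\le\Lambda(P+\delta^{-1}).
\]
The field $Z=Y-\Psi$ is solenoidal and vanishes on $\Gamma$. In case (E) it is tangent to $\Sigma$, where $\omega=0$. So \eqref{test} and \eqref{key} give
\[
\int_G\rho|\omega|^2=\int_G\omega\cdot(\curl\Psi+u\times\Psi)+\int_DF\cdot(Y-\Psi).
\]
By Hardy's inequality for $u-A$,
\[
\|u\times\Psi\|_2\le\Bigl\|\frac{u-A}{d}\Bigr\|_{L^2(U)}\|d\,\Psi\|_\infty+CN\|\Psi\|_2\le\Lambda\bigl(\eps(\delta)J+P+\delta^{-1}\bigr).
\]
Since $\|Y\|_{L^2(D)}\le\Lambda(1+J)$ and $\rho\ge1$ in $D$, the claim follows.
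\end{proof}

\begin{corollary}\label{cor:absorb}
If $m=2$ and $J\le\Lambda(1+\|\omega\|_{L^2(D)})$, then $J\le\exp\exp(CN)$.
\end{corollary}

\begin{proof}
Put $\ell=\log(1/\delta)$, so that $1\le\ell\le\delta^{-1}$ and $\delta^{-1}J^{1/2}\le J/\ell+\delta^{-3}$. Lemmas~\ref{lem:mod} and \ref{lem:H2}, Proposition~\ref{prop:ens} and $J_\delta\le CJ$ give
\[
\int_D|\omega|^2\le\Lambda(J+1)\bigl(J/\ell+\delta^{-3}\bigr)\le\Lambda\bigl(J^2/\ell+\delta^{-7}\bigr).
\]
By the hypothesis, $J^2\le\Lambda_1(J^2/\ell+e^{7\ell})$, where $\Lambda_1=e^{CN}$ does not depend on $\delta$. Choose $\ell=\max\{2\Lambda_1,\log(1/\delta_0)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bdd}]
For $v\in H^1_0$ we have $\|\nabla v\|_2^2=\|\curl v\|_2^2+\|\div v\|_2^2$. Applying this to $u$ minus an extension of $a$ gives $J\le C(\|\omega\|_2+N)$. Part (a) now follows from Corollary~\ref{cor:absorb} and Lemma~\ref{lem:degree}.

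For (b) we may assume $J\ge1/\delta_0$. Lemma~\ref{lem:H2} with $\delta=\delta_0$ gives $P\le\Lambda J$. Proposition~\ref{prop:ens} with $\delta=1/J$ then gives $J^2\le\Lambda(J_{1/J}+1)J$.
\end{proof}

\section{Plane exterior domains}\label{sec:ext}

We now work in case (E). If $\Phi>0$, the density $\rho$ may be very small near $\Sigma$, so the weighted identity does not by itself bound the total enstrophy uniformly in $R$. The condition $\omega=0$ on $\Sigma$ provides the missing control, through the head pressure.

We regard $\omega$ as a scalar and write $v^\perp=(-v_2,v_1)$. Where $|x|>L$, equation \eqref{Lamb} becomes
\begin{equation}\label{conj}
\nabla\theta=(\nabla\omega-\omega u)^\perp,\qquad\text{whence}\qquad\Delta\omega=u\cdot\nabla\omega.
\end{equation}

\begin{lemma}\label{lem:head}
For $L<r<R$ we have $\max_\Sigma|\theta|\le\max_{\partial B_r}|\theta|$.
\end{lemma}

\begin{proof}
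Put $X=\nabla\omega-\omega u$. On $\Sigma$ the field $X=\nabla\omega$ is normal, so $\nabla\theta$ is tangent. If $\theta$ is constant on $\Sigma$, then $\omega$ and $\nabla\omega$ vanish there. By unique continuation $\omega\equiv0$ in $\{r\le|x|\le R\}$, so $\theta$ is constant in this annulus and the claim holds.

Suppose instead that $\theta|_\Sigma$ is not constant and that the claim fails. By Sard's theorem, $\theta$ attains on $\Sigma$ a value $t$ which is regular in the closed annulus and satisfies $|t|>\max_{\partial B_r}|\theta|$. The level set $\{\theta=t\}$ misses $\partial B_r$ and is transversal to $\Sigma$. It therefore contains an arc with both ends on $\Sigma$.

By \eqref{conj}, $X$ is tangent to this arc and does not vanish on it. Parametrizing the arc as an integral curve of $X$, we find
\[
\dot\omega=X\cdot\nabla\omega=|X|^2+(u\cdot X)\,\omega.
\]
Since $\omega=0$ at the initial point, this linear equation forces $\omega>0$ at the final point. This contradicts \eqref{outer}.
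\end{proof}

\begin{lemma}\label{lem:far}
$\displaystyle\int_G|\nabla u|^2\le\Lambda(1+J)\bigl(1+\|\omega\|_{L^2(D)}\bigr)$.
\end{lemma}

\begin{proof}
Put $E=(1+J)\|\omega\|_{L^2(D)}$ and $\mathcal A=\{L+1<|x|<L+2\}$.

\smallskip\noindent{\bf Step 1.} We bound $\theta$. Let $\eta$ be a cut-off supported in $\{L<|x|<L+3\}$ and equal to $1$ on $\mathcal A$. Testing the vorticity equation with $\eta^2\omega$ gives
\[
\int|\nabla(\eta\omega)|^2=\int\omega^2|\nabla\eta|^2+\int\eta\,\omega^2\,u\cdot\nabla\eta\le CE^2+C\|\eta\omega\|_4\|\omega\|_{L^2(D)}\|u\|_{L^4(D)}.
\]
By Sobolev's inequality $\|\nabla(\eta\omega)\|_2\le CE$, and so $\int_{\mathcal A}|\nabla\theta|\le CE$ by \eqref{conj}. Normalize the pressure by $\int_{\mathcal A}\theta=0$. Poincar\'e's inequality gives $\int_{\mathcal A}|\theta|\le CE$. Hence some circle $\partial B_r\subset\mathcal A$ has $\int_{\partial B_r}(|\theta|+|\nabla\theta|)\le CE$, and $|\theta|\le CE$ on it. By Lemma~\ref{lem:head},
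\begin{equation}\label{theta}
\int_{\mathcal A}|\theta|+\max_\Sigma|\theta|\le CE.
\end{equation}

\noindent{\bf Step 2.} We bound the total enstrophy. Fix $h\in C_c^\infty(\mathcal A)$ with $\int h=1$. The divergence equation is solvable in $H^1_0$ for every $L^2$ datum of mean zero, with a linear estimate, \cite[Chapter III]{Ga}. Using this in $D$, we find $A_1\in H^1(G)$ vanishing outside $D$, with
\[
A_1=a\ \text{ on }\Gamma,\qquad\div A_1=-\Phi h,\qquad\|A_1\|_{H^1}\le CN.
\]
Taking $Z=u-A_1$ in \eqref{test} yields
\[
\int_G\omega^2=\int_D\omega\cdot(\curl A_1+u\times A_1)+\int_DF\cdot(u-A_1)+\Phi\int_{\mathcal A}h\theta-\frac{\Phi}{2\pi R}\int_\Sigma\theta.
\]
By H\"older's inequality and \eqref{theta}, the right-hand side is at most $CN(E+J+N)$.

\smallskip\noindent{\bf Step 3.} Since $\div u=0$, we have $\omega^2=|\nabla u|^2+2\det\nabla u$. Moreover,
\[
2\int_G\det\nabla u=\oint_{\partial G}(u_1\,du_2-u_2\,du_1).
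\]
The contribution of $\Gamma$ is at most $CN^2$ in absolute value. The radial component of $u$ is constant on $\Sigma$, so the contribution of $\Sigma$ equals $R^{-1}\int_\Sigma|u|^2\ge0$. Hence $\int_G|\nabla u|^2\le\int_G\omega^2+CN^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ext}]
Since $u=a$ on $\Gamma$, we have $J\le C(\|\nabla u\|_{L^2(D)}+N)$. Lemma~\ref{lem:far} then implies $J\le\Lambda(1+\|\omega\|_{L^2(D)})$, so Corollary~\ref{cor:absorb} bounds $J$. A second use of Lemma~\ref{lem:far} gives
\[
\|\nabla u\|_{L^2(\Omega\cap B_R)}\le\exp\exp(CN),
\]
with $C$ independent of $R$.

By \eqref{Nav2}, condition \eqref{outer} is the Navier condition with $\beta=2/R=2\kappa$ and $b=0$. Lemma~\ref{lem:degree} therefore provides a solution $u_R$ of (E) for each $R>L+4$. These solutions are bounded in $H^1(\Omega\cap B_r)$ for every fixed $r$. Along a sequence $R\to\infty$ they converge weakly in each of these spaces, and strongly in $L^4(\Omega\cap B_r)$. The limit is a weak solution of \eqref{NS}, \eqref{Dir} obeying the stated bound. It is smooth by the regularity theory recalled in Appendix~\ref{app:degree}.
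\end{proof}

\appendix

\section{From a priori bounds to existence}\label{app:degree}

We use the standard local regularity of the Stokes system. For a smooth boundary and smooth Dirichlet or Navier data, an $H^1$ weak solution with force in $W^{k,q}$, where $k\ge0$ and $3/2\le q<\infty$, belongs to $W^{k+2,q}$ up to the boundary; see \cite{Ga,SS,AACG}. Since $m\le3$, the usual bootstrap from $(u\cdot\nabla)u\in L^{3/2}$ shows that $H^1$ weak solutions of \eqref{NS} are smooth.

\begin{lemma}\label{lem:degree}
Let $G$ be a smooth bounded domain. On each component of $\partial G$ impose either \eqref{Dir}, or \eqref{Nav} with $\beta\ge\max\{0,2\kappa\}$, and let the total flux be zero. Suppose that the smooth solutions with data $\lambda(F,a,\alpha,b)$, $0\le\lambda\le1$, are bounded in $H^1$. Then a smooth solution exists for $\lambda=1$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of solenoidal $H^1$ fields which are tangent to $\partial G$ and vanish on the Dirichlet components. By \eqref{Reilly}, the Stokes form $2\int|e(v)|^2+\int_{\partial G}\beta|v|^2$ is at least $\int|\nabla v|^2$ on $\mathcal V$. So the linear problem is uniquely solvable.

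Let $\mathcal K(\lambda,\mu,w)$ be its solution with boundary data $\lambda(a,\alpha,b)$ and force $\lambda F-\mu(w\cdot\nabla)w$. The map $\mathcal K:[0,1]^2\times H^1\to H^1$ is continuous and compact, because $L^{3/2}$ embeds compactly in $(H^1)^*$. Move $(\lambda,\mu)$ from $(0,0)$ to $(0,1)$, and then to $(1,1)$. On the first segment, testing with $u$ shows that the only fixed point is $0$. On the second, the fixed points are bounded by assumption. Hence $I-\mathcal K(1,1,\cdot)$ has Leray--Schauder degree one on a large ball.
\end{proof}

\section{A solenoidal extension}

We keep the notation $d$, $U$, $\delta_0$ of Section~\ref{sec:dir}.

\begin{lemma}\label{lem:ext}
Let the function $g$ and the field $B$ be smooth on $\overline U$, and let $w=\nabla g+B$ be tangent to $\Gamma$. For $\delta\le\delta_0$ put
\[
q=\sup_{|x-y|\le\delta}|g(x)-g(y)|+\delta\|B\|_\infty.
\]
There is a smooth solenoidal field $\Psi$, supported in $\{d\le\delta\}$, with $\Psi=w$ on $\Gamma$ and
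\[
d\,|\Psi|\le Cq,\qquad\|\Psi\|_{H^1}\le C\bigl(\|w\|_{H^1(U)}+\delta^{-1}\|w\|_{L^2(U)}\bigr).
\]
\end{lemma}

\begin{proof}
For $\vp\in C_c^\infty(B_{1/2})$ and $d(x)\le\delta_0$ define
\[
\CM_\vp v(x)=\int v(x+d(x)z)\,\vp(z)\,dz.
\]
For $|z|\le1/2$ the maps $x\mapsto x+d(x)z$ are uniformly bi-Lipschitz, with values in $\overline U$. Thus $\|\CM_\vp v\|_2\le C_\vp\|v\|_{L^2(U)}$. The chain rule and integration by parts give
\[
\partial_i\CM_\vp v=\CM_\vp\partial_iv+\partial_id\sum_j\CM_{z_j\vp}\partial_jv,\qquad d\,\CM_\vp\partial_jv=-\CM_{\partial_j\vp}v.
\]
Fix $\vp$ with $\int\vp=1$ and put $W=\CM_\vp w$. Then $W=w$ on $\Gamma$, and the two rules imply
\[
\|W\|_2+\|d\,\nabla W\|_2\le C\|w\|_{L^2(U)},\qquad\|\nabla W\|_2+\|d\,\nabla^2W\|_2\le C\|w\|_{H^1(U)}.
\]
They also express $d\,W$ and $d^2\nabla W$ as combinations, with bounded coefficients, of terms $\CM_{\partial_j\psi}g$ and $d\,\CM_\psi B$ for fixed kernels $\psi$. Since $\int\partial_j\psi=0$, it follows that $d|W|+d^2|\nabla W|\le Cq$ where $d\le\delta$.

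Let $\chi$ be a smooth cut-off equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Set
\[
\Psi=\curl\bigl(\chi(d/\delta)\,d\;W\times\nabla d\bigr).
\]
On $\Gamma$ we have $\Psi=\nabla d\times(w\times\nabla d)=w$. Finally,
\[
|\Psi|\le C(|W|+d|\nabla W|),\qquad|\nabla\Psi|\le C\bigl(\delta^{-1}|W|+|\nabla W|+d|\nabla^2W|\bigr),
\]
and the stated bounds follow.
\end{proof}

\end{document}
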